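\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\mm}{\mathfrak m}

\title[Type I Ricci flows at the singular time]{The structure of a Type I Ricci flow\\ at the singular time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 35K55, 58J35}

\begin{document}
\begin{abstract}
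We show that the space left at the singular time by a closed Type I Ricci flow is a smooth Riemannian manifold on an open dense set. Over this set the flow collapses along fibrations whose rescaled fibres converge to closed shrinking solitons. No stability, integrability or K\"ahler assumption is made. We also show that the total volume is asymptotic to a positive multiple of $|t|^{(n-k)/2}$, where the integer $k$ is the dimension of the smooth part.
\end{abstract}
\maketitle

\section{Introduction}

Let $(g(t))_{t\in[-T,0)}$ solve the Ricci flow equation $\partial_tg=-2\ric(g)$ on a closed connected manifold $M^n$, and suppose that it becomes singular at $t=0$. Throughout, the flow is of \emph{Type I}:
\begin{equation}\label{typeI}
\sup_M|\Rm(g(t))|\le C_0/|t|.
\end{equation}
Parabolic blow-ups at a fixed point then subconverge to gradient shrinking Ricci solitons, the \emph{tangent flows} \cite{Naber}. These are non-flat exactly on the set $\Sigma$ of points near which the curvature is unbounded \cite{EMT}.

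Gianniotis \cite{G1} stratified $\Sigma$ by the sets $\Sigma_j$ of points at which no tangent flow splits $\R^{j+1}$. He covered $\Sigma_j$ by countably many sets of volume $O(|t|^{(n-j)/2-\varepsilon})$. In that paper volume decay is a substitute for dimension, because no limit space at the singular time was available. Here we describe such a space, and we show that its dimension determines the exact decay rate of the volume.

\begin{definition}
Let $d_t$ be the distance of $g(t)$ and $d_0=\lim_{t\to0}d_t\in[0,\infty]$. The \emph{terminal space} $X$ is the topological quotient of $M$ by the relation $d_0(x,x')=0$, and $\pi:M\to X$ is the projection.
\end{definition}

We will see that the limit exists and that $X$ is compact and metrizable. The density $\Theta$ of \cite{G1}, which is the Gaussian density of any tangent flow, descends to $X$.

Much has been learnt since \cite{G1} about the size of singular sets. Quantitative stratification is carried out in \cite{G2}, and an $L^1$ curvature bound is proved in \cite{GL}. For general closed flows, Bamler \cite{Bam} and Fang and Li \cite{FL1,FL2} construct a final time-slice, bound the dimension of its strata and prove rectifiability of the cylindrical ones. Y.~Li proves uniqueness of tangent flows $\R^k\times N$ with $N$ closed Einstein \cite{Li1}, and finds bi-Lipschitz coordinates on the corresponding strata \cite{Li2}. He also shows that the volume is $O(|t|)$ if it tends to zero. In the K\"ahler setting, the tangent flows of collapsing Fano bundles are studied in \cite{JS}. To our knowledge, it has remained open whether the collapsed part of the limit of a Riemannian flow is smooth anywhere, and which rates of volume decay can occur. We answer both questions for Type I flows.

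\begin{theorem}\label{main}
The set $\cR\subset X$ of continuity points of $\Theta$ is open and dense. Each component of $\cR$ is a $C^\infty$ manifold with a $C^\infty$ Riemannian metric $g_X$, whose distance agrees locally with $d_0$.

Moreover, each point of a $k$-dimensional component has a neighbourhood $\Omega$ for which there are open sets $U_t\subset M$ and smooth fibre bundles $\pi_t:U_t\to\Omega$, for $t$ near $0$, with the following properties.
\begin{enumerate}
\item Each compact subset of $\pi^{-1}(\Omega)$ lies in $U_t$ for $t$ near $0$, and $\pi_t\to\pi$ uniformly on it.
\item For some $a>0$, $g(t)=(1+O(|t|^a))\,\pi_t^*g_X$ on the orthogonal complement of the fibres.
\item For each $p\in\Omega$, the fibres $(\pi_t^{-1}(p),|t|^{-1}g(t))$ converge smoothly, up to diffeomorphisms, to a closed shrinking soliton $N_p^{n-k}$. The tangent flow at every point of $\pi^{-1}(p)$ is unique and equals $\R^k\times N_p$.
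\end{enumerate}
\end{theorem}

Write $\cR_k$ for the union of the $k$-dimensional components. Then $\cR_n=\pi(M\setminus\Sigma)$, where $N_p$ is a point, and $\cR_{n-1}=\emptyset$.

\begin{theorem}\label{volume}
Let $k$ be the largest integer with $\cR_k\neq\emptyset$. Then
\[
\lim_{t\to0}\ |t|^{-\frac{n-k}{2}}\vol(M,g(t))\quad\text{exists and lies in }(0,\infty).
\]
In fact, the measures $|t|^{-(n-k)/2}\pi_*dV_{g(t)}$ converge weakly to a measure $\mm$ on $X$. Its support is $\overline{\cR_k}$, and $d\mm=\vol(N_p)\,dV_{g_X}$ on $\cR_k$. Over $\mm$-almost every point the tangent flow is unique, and is the product of $\R^k$ with a closed shrinking soliton.
\end{theorem}

Along a K\"ahler--Ricci flow the volume is a polynomial in $t$, for cohomological reasons. Theorem \ref{volume} shows that the order of vanishing is quantized for Type I flows with no such structure. When the whole manifold is singular, it also gives the sharp form of the volume estimate in \cite[Corollary 1.1]{G1}.

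\begin{corollary}\label{cor}
Suppose that $\vol(M,g(t))\to0$, and let $k$ be as in Theorem \ref{volume}.
\begin{enumerate}
\item We have $M=\Sigma=\Sigma_k$, and $\vol_{g(t)}(\Sigma_k)\sim c\,|t|^{(n-k)/2}$ with $c>0$.
\item If $k\geq n-3$, or if $n\le4$, then $\mm(X\setminus\cR_k)=0$.
\end{enumerate}
\end{corollary}

Finite time singularities on closed K\"ahler surfaces are always of Type I \cite{CCHZ,XZ}, so the theorems apply to them unconditionally. Theorem \ref{main} is new on the interior of $\pi(\Sigma)$, that is, where the flow collapses. We do not prove that the components of $\cR$ have equal dimension, that $d_0$ is finite everywhere, or that Corollary \ref{cor}(2) holds for all $k$.

The difficulty is that the fibres may be arbitrary shrinking solitons. They can be unstable and can have non-integrable deformations. A priori, derivatives of the metric along the base can therefore grow like $|t|^{-\Lambda}$ with $\Lambda$ large. However, $\Lambda$ does not depend on the order of the derivative. So, on a region of the base of size $|t|^{\eta/2}$, the metric agrees with its Taylor polynomial of degree $m\gg\Lambda/\eta$, up to an error which the instability cannot amplify. If a definite proportion of the fibres are almost solitons, then the unstable part of this polynomial is small on a set of definite measure, and hence everywhere. This controls the flow on regions far larger than the parabolic scale.

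Several ingredients come from earlier work. We use the density and the splitting argument of \cite{G1}, and solutions of the heat equation as coordinates, as in \cite{Bam,Li2}. Alternating propagation with improvement goes back to \cite{CIM}; like \cite{Li1}, we localize it by Kotschwar's energy method \cite{Kot1}. We also use the \L ojasiewicz inequality of Sun and Wang \cite{SW}, and the induction on density drop of Naber and Valtorta \cite{NV}. Higher order estimates along the base of a collapsing fibration were obtained for Calabi--Yau metrics, by a different method, by Hein and Tosatti \cite{HT}.

Section \ref{prelim} contains the background material. In Section \ref{charts} we prove the improvement estimate and iterate it. Theorem \ref{main} is proved in Section \ref{reg}, and Theorem \ref{volume} and Corollary \ref{cor} in Section \ref{decay}.

\section{Preliminaries}\label{prelim}

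We assume $T>1$, and all constants may depend on the flow. A \emph{shrinker} is a complete manifold with $\ric+\nabla^2f=g/2$.

\subsection{Blow-up limits and the terminal space}
Put $g_r(t)=r^{-2}g(r^2t)$. By \eqref{typeI} and non-collapsing \cite{Per}, any sequence $(M,g_{r_i}(t),x_i)$ with $r_i\to0$ subconverges smoothly to a complete flow on $(-\infty,0)$. We call its slice at time $-1$ a \emph{model}. Pointed limits of models are models. Hence the family
\[
\cN_k(A)=\{N^{n-k}\text{ a closed shrinker}:\ \operatorname{diam}N\le A,\ \R^k\times N\text{ is a model}\}
\]
is compact in the smooth topology.

A subset of $M$ has \emph{size $r$} if its $g(-r^2)$-diameter is at most $r$. For $r\le1$ the flows $g_r$ have uniformly bounded geometry on compact subintervals of $[-1,0)$. So, for $\sigma\le1$, a set of $g(-r^2)$-diameter at most $Ar$ is a union of $C(A,\sigma)$ sets of size $\sigma r$, and its $g(-r^2)$-volume is at most $C(A)r^n$.

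By \cite[Lemma 8.3]{Per} and \eqref{typeI}, there is $D$ such that $d_t-D\sqrt{|t|}$ is non-decreasing. Thus $d_0$ exists, and $d_0(x,x')=0$ if and only if $d_t(x,x')\le D\sqrt{|t|}$ for all $t$. This relation is closed, so $X$ is compact and metrizable. The same monotonicity shows that
\begin{equation}\label{close}
t_i\to0,\quad d_{t_i}(x_i,x_i')\to0,\quad\pi(x_i)\to p\quad\Longrightarrow\quad\pi(x_i')\to p.
\end{equation}

\subsection{The reduced volume and the density}
We recall the following from \cite{Naber} and \cite[Sections 2 and 3]{G1}. Each $x\in M$ has a non-empty compact family of singular reduced distances $l(\cdot,\tau)$. They satisfy
\begin{equation}\label{lbound}
A^{-1}\big(1+d_{-\tau}(x,\cdot)/\sqrt\tau\big)^2-A\le l(\cdot,\tau)\le A\big(1+d_{-\tau}(x,\cdot)/\sqrt\tau\big)^2,
\end{equation}
as well as scale invariant local Lipschitz bounds. The reduced volume $\mathcal V_l(\tau)=\int(4\pi\tau)^{-n/2}e^{-l}dV_{g(-\tau)}\in(0,1]$ is non-increasing. The function $V(x,r)=\min_l\mathcal V_l(r^2)$ is non-increasing in $r$ and lower semicontinuous in $x$, and $\Theta(x)=\lim_{r\to0}V(x,r)$.

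Along a blow-up sequence, the rescaled functions $l$ and their reduced volumes subconverge. If the limit reduced volume is constant, then the limit function satisfies $\ric+\nabla^2l=g/2\tau$. The constant is then the Gaussian density of the shrinker, which is an isometry invariant.

\begin{definition}
A pair $(x,r)$ is \emph{$\zeta$-pinched} if $r\le\zeta$ and $V(x,\zeta r)\le V(x,r/\zeta)+\zeta$. A sequence $(x_i,r_i)$ is \emph{pinched} if its terms are $\zeta_i$-pinched with $\zeta_i\to0$.
\end{definition}

The next lemma is a version of \cite[Theorem 4.1]{G1} with moving base points.

\begin{lemma}\label{spine}
There is $D_1$ with the following property. The model of a convergent pinched sequence $(x_i,r_i)$ is a shrinker of Gaussian density $\lim V(x_i,r_i)$. For $t\geq-1$ write the limit flow as $\R^j\times N(t)$, where $N$ splits no line. Then the $N$-components of all subsequential limits of points $x_i'$, with $(x_i',r_i)$ pinched, form a set of diameter at most $D_1\sqrt{|t|}$ in $N(t)$.
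\end{lemma}
\begin{proof}
Let $l_i$ realize $V(x_i,\zeta_ir_i)$. For $\tau\in[\zeta_i^2,\zeta_i^{-2}]$ we have
\[
V(x_i,r_i/\zeta_i)\le\mathcal V_{l_i}(r_i^2\tau)\le V(x_i,\zeta_ir_i).
\]
So the limit reduced volume is constant, which proves the first claim.

In the same way, each limit point $x'$ has a soliton potential satisfying \eqref{lbound} about $x'$. Two potentials differ by a function with vanishing Hessian. At a fixed time they therefore all have the form $|y-y'|^2/4\tau+f+\text{const}$, with the same function $f$ on $N$. By \eqref{lbound}, the $N$-component of $x'$ lies within $C\sqrt\tau$ of a fixed minimum point of $f$.
\end{proof}

A sequence with fixed base point and $r_i\to0$ is pinched. Points with the same image in $X$ have isometric tangent flows. Hence $\Theta$ descends to a lower semicontinuous function on $X$.

\subsection{Closed shrinkers}
Let $(N,\gamma,f)$ range over $\cN_k(A)$. Put $\Delta_f=\Delta-\nabla_{\nabla f}$, and $L=\Delta_f+2\Rm$ on symmetric $2$-tensors. The maximum principle and interior estimates give
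\begin{equation}\label{semigroup}
\|e^{sL}v\|_{C^q}\le C_q\,e^{\Lambda s}\|v\|_{C^0}\qquad(s\geq1),
\end{equation}
where $\Lambda\geq1$ depends only on $n$ and $C_0$.

For any metric $\gamma'$ on $N$, let $f'$ be the solution with mean zero of $\Delta f'=\bar R-R$, where $\bar R$ is the mean scalar curvature. Set
\[
S(\gamma')=\ric(\gamma')+\nabla^2f'-\gamma'/2.
\]
The map $S$ is smooth from $C^3$ to $C^0$, and it vanishes at every shrinker.

\begin{lemma}\label{linear}
For $s\geq1$ there is a linear map $Z$ from symmetric $2$-tensors to vector fields, with $\|Z(v)\|_{C^q}\le C(q,s)\|v\|_{C^3}$ for all $q$, such that
\[
e^{sL}v=e^{L}v+\Lie_{Z(v)}\gamma-2\int_1^se^{\sigma L}DS_\gamma(v)\,d\sigma.
\]
\end{lemma}
\begin{proof}
We use two standard identities on a shrinker \cite{CZ,CM}:
\[
2DS_\gamma(v)=-Lv+\Lie_W\gamma,\qquad L(\Lie_\xi\gamma)=\Lie_{(\Delta_f+\frac12)\xi}\,\gamma.
\]
Here $W=\operatorname{div}v-v(\nabla f)-\frac12\nabla\operatorname{tr}v+\nabla\dot f$, and $\dot f$ is the variation of $f'$. Insert them into $e^{sL}v-e^Lv=\int_1^se^{\sigma L}Lv\,d\sigma$, and put $Z(v)=\int_1^se^{\sigma(\Delta_f+1/2)}W\,d\sigma$.
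\end{proof}

Let $\mu=\mu(\cdot,1)$ be Perelman's entropy. For a closed shrinker, $e^\mu$ is the Gaussian density.

\begin{theorem}[Sun--Wang {\cite[Section 3]{SW}}]\label{loj}
A closed shrinker $\gamma$ has a neighbourhood in the smooth topology on which the minimizer $f$ defining $\mu$ is unique and depends smoothly on the metric. On this neighbourhood, for some $\alpha\in[\frac12,1)$,
\[
|\mu(\gamma')-\mu(\gamma)|^{\alpha}\le C\,\|\ric(\gamma')+\nabla^2f-\gamma'/2\|_{L^2}.
\]
\end{theorem}

In particular, the Gaussian density takes finitely many values on $\cN_k(A)$.

\section{Fibred charts beyond the parabolic scale}\label{charts}

In this section we fix $1\le k\le n-2$ and a family $\cN=\cN_k(A)$.

\subsection{The improvement estimate}
A \emph{heat map} is a solution $u:M\times[t_0,0)\to\R^k$ of $\partial_tu=\Delta u$, with $t_0\geq-1$, whose differential has operator norm at most $4$. Any such bound is preserved by the flow. Interior estimates give $|\nabla^qu|\le C_q\min(|t|,t-t_0)^{(1-q)/2}$ for $q\geq1$. Hence $u(\cdot,t)$ converges to a continuous map $u_0$, and
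\begin{equation}\label{drift}
|u(\cdot,t)-u_0|\le D_2\sqrt{|t|},
\end{equation}
where $D_2$ depends only on the flow. The map $u_0$ descends to $X$. We write $G=(\langle\nabla u^a,\nabla u^b\rangle)_{a,b}$ for the Gram matrix of $u$.

Cubes are closed, and $aQ$ is the cube concentric with $Q$ and $a$ times as large. Fix an integer $m$.

\begin{definition}
Let $Q\subset\R^k$ be a cube of side $\ell$, let $2r^2\le|t_0|$, and put $K=\ell/r$. A \emph{chart of scale $r$ over $Q$} is an embedding $\Psi:3Q\times N\to M$, with $(N,\gamma)\in\cN$, such that $u(\Psi(y,z),-r^2)=y$.
\end{definition}

Given a chart, write
\[
r^{-2}\Psi^*g(-r^2)=r^{-2}dy^2+\gamma+h.
\]
Split $h$ into blocks $h^{yy},h^{yz},h^{zz}$, using the coframe $dy/r$. With norms taken in the metric $r^{-2}dy^2+\gamma$, put
\begin{align*}
[h]&=\sum_{|\alpha|\le m}\ell^{|\alpha|}\|\partial_y^\alpha h\|_{C^3(3Q\times N)},\\
b&=\sup_{y\in3Q}\big(\|h^{yz}(y)\|_{C^3(N)}+\|d_zh^{yy}(y)\|_{C^2(N)}\big),\qquad \beta=b+K^{-1}.
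\end{align*}
Thus $\beta$ measures how far the metric is, locally, from a product.

The fibre over $y$ carries the metric $\gamma_y=\gamma+h^{zz}(y)$. Given $\delta>0$, we call $y$ \emph{good} if $\|\gamma_y-\gamma'\|_{C^3(\gamma')}<\delta^2$ for some metric $\gamma'$ with $(N,\gamma')\in\cN$.

\begin{proposition}\label{step}
There is $c\in(0,\frac14]$, depending only on $\cN$, with the following property. Let $\eta\in(0,\frac12]$, $m\geq2\Lambda/\eta+1$ and $\omega\in(0,1)$. Then there are $\theta,\delta\in(0,1)$ and $C_*<\infty$, with $1/\theta\in\mathbb N$, such that the following holds with $\lambda=\theta^{1/\eta}$.

Let $\Psi$ be a chart of scale $r$ over $Q$ with
\begin{equation}\label{hyp}
[h]\le\delta,\qquad \beta\le\delta^2,\qquad|G(\cdot,-r^2)-I|\le\delta^2\ \text{ on }\im\Psi.
\end{equation}
Let $Q'\subset Q$ be a cube of side $\theta\ell$ whose good points have measure at least $\omega|Q'|$. Then there is a chart $\Psi'$ of scale $\lambda r$ over $Q'$ such that:
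\begin{enumerate}
\item $[h']\le\delta$ and $b'\le\lambda^cb+C_*K^{-1}$;
\item $\Psi(2Q'\times N)\subset\im\Psi'\subset\im\Psi$;
\item $|G(x,t)-G(x,-r^2)|\le C_*\beta$ for $x\in\im\Psi'$ and $t\in[-r^2,-\lambda^2r^2]$;
\item for $y\in Q'$, the Ricci flow $\gamma_y(t)$ with $\gamma_y(-1)=\gamma_y$ has curvature at most $C_*$ on $[-1,-\lambda^2]$. Up to a diffeomorphism, $\lambda^{-2}\gamma_y(-\lambda^2)$ is within $C_*\beta$ in $C^3$ of the fibre metric of $\Psi'$ over $y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale so that $r=1$ and $\ell=K\geq\delta^{-2}$. Constants $C$ are independent of $\theta$ and $\delta$. Constants $C_*$, and those implicit in $O_*$, may depend on $\theta$ and on the order of a derivative, but not on $\delta$ or $K$. We choose first $\theta$ and then $\delta\le\theta^m$ small.

Pick a good point $y_*\in Q'$, and replace $\gamma$ by the corresponding $\gamma'$. This changes the norms by bounded factors. We then have
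\begin{equation}\label{centre}
[h]\le C\delta,\qquad\|h(y_*)\|_{C^3(N)}\le C\delta^2.
\end{equation}

\emph{Step 1: a complete comparison flow.}
Let $\gamma(t)=|t|\phi_t^*\gamma$ be the flow of the shrinker, and put $\bar g(t)=dy^2+\gamma(t)$. Let $\chi(y)$ be supported in $3Q$ and equal to $1$ on $2Q$, with $|\partial^\alpha\chi|\le C_\alpha K^{-|\alpha|}$. For small $\delta$, Schauder theory gives a Ricci--DeTurck flow $\bar g(t)+h(t)$ on $\R^k\times N\times[-1,-\lambda^2]$, with background $\bar g(t)$ and $h(-1)=\chi h$.

The equation has the form $\partial_th=\Delta_Lh+\mathcal Q(h)$. Here $\Delta_L$ is the Lichnerowicz Laplacian of $\bar g(t)$, and $\mathcal Q$ is quasilinear and vanishes to second order. Let $h^{\rm lin}$ solve $\partial_th^{\rm lin}=\Delta_Lh^{\rm lin}$ with the same initial data.

The equation is invariant under translations in $y$. So $\partial_y^\alpha h$ solves a linear parabolic system, whose source consists of products of at least two lower $y$-derivatives, of total order $|\alpha|$. By induction on $|\alpha|\le m$, we get $\|\partial_y^\alpha h(t)\|_{C^{2,1/2}}\le C_*\delta K^{-|\alpha|}$. Interior estimates then give, at $t=-\lambda^2$ and for every $q$,
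\begin{equation}\label{schauder}
K^{|\alpha|}\|\partial_y^\alpha h\|_{C^q}\le C_*\delta,\qquad K^{|\alpha|}\|\partial_y^\alpha(h-h^{\rm lin})\|_{C^q}\le C_*\delta^2.
\end{equation}

\emph{Step 2: comparison with the given flow.}
Let $\Phi_t$, with $\Phi_{-1}=\mathrm{id}$, be the diffeomorphisms for which $\hat g=\Phi_t^*(\bar g+h)$ is a Ricci flow. They move points by $O_*(\delta)$, and they solve the harmonic map heat flow from $\hat g(t)$ to $\bar g(t)$. Hence $\hat u=y\circ\Phi_t$ solves the heat equation of $\hat g$.

Use $\Psi$ to regard $(g,u)$ as defined on $3Q\times N$. At $t=-1$ it agrees with $(\hat g,\hat u)$ on $2Q\times N$. Apply Shi's local estimates with controlled initial data \cite[Chapter 3]{MT}, and the analogous estimates for the heat equation. They bound all derivatives of the two curvature tensors, and of $du$ and $d\hat u$, on $\frac74Q\times N$.

Put $a=g-\hat g$, $A=\nabla-\hat\nabla$, $B=\Rm-\widehat{\Rm}$ and $w=u-\hat u$. As in \cite{Kot1},
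\begin{align*}
|\partial_ta|+|\partial_tA|&\le C_*(|a|+|A|+|B|+|\nabla B|),\\
(\partial_t-\Delta)B&=\operatorname{div}O_*(|a|+|A|)+O_*(|a|+|A|+|B|),
\end{align*}
and clearly $(\partial_t-\Delta)w=O_*(|a|+|A|)$. Let $\psi$ be the function $e^{-\operatorname{dist}(y,\frac32Q)}$, cut off within unit distance of the boundary of $\frac74Q$. Then $\mathcal E=\int\psi^2(|a|^2+|A|^2+|B|^2+|w|^2)$ satisfies
\[
\mathcal E'\le C_*\mathcal E+C_*K^ke^{-K/8},\qquad\mathcal E(-1)=0.
\]
We apply Gronwall's inequality and interpolate. At $t=-\lambda^2$, on $4Q'\times N$, this gives
\begin{equation}\label{compare}
\big\|(\Psi\circ\Phi_t^{-1})^*(g,u)-(\bar g+h,\,y)\big\|_{C^q}\le C_*K^{-q}\qquad\text{for every }q.
\end{equation}

\emph{Step 3: the linear evolution.}
Use $\phi_{-\lambda^2}$ to identify $\lambda^{-2}\bar g(-\lambda^2)$ with $\lambda^{-2}dy^2+\gamma$. Let $H$ and $H^{\rm lin}$ be the tensors corresponding to $\lambda^{-2}h(-\lambda^2)$ and $\lambda^{-2}h^{\rm lin}(-\lambda^2)$. Let $[\,\cdot\,]'$ denote the norm $[\,\cdot\,]$ for the scale $\lambda$ and the side $\theta K$, taken over $4Q'\times N$.

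Put $s=-2\log\lambda$. Let $h^\flat$ be the convolution of $\chi h$, in $y$, with the Euclidean heat kernel at time $1-\lambda^2$. Separation of variables and the soliton equation give
\[
H^{\rm lin}(y)=e^{sL}h^\flat(y).
\]
Here $L$ acts as $\Delta_f$ on the blocks $yy$ and $yz$, which are functions and $1$-forms on $N$. On these blocks $e^{sL}$ does not increase the $C^0$ norm. The tensor $h^\flat$ obeys the same derivative bounds as $\chi h$, and $\|h^\flat(y)-h(y)\|_{C^3(N)}\le C\delta/K$ for $y\in2Q$.

Let $P$ be the Taylor polynomial of $h^\flat$ at $y_*$ of degree $m-1$, in the variable $(y-y_*)/\theta K$. By \eqref{centre}, its coefficients are at most $C\theta\delta$ in $C^3(N)$. Taylor's theorem and \eqref{semigroup} give, on $4Q'$,
\begin{equation}\label{taylor}
\begin{gathered}
\|h^\flat(y)-P(y)\|_{C^3(N)}\le C\theta^m\delta,\\
[e^{sL}(h^\flat-P)]'\le C\lambda^{-2\Lambda}\theta^m\delta\le C\theta\delta.
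\end{gathered}
\end{equation}
The last inequality uses $m\geq2\Lambda/\eta+1$.

If $y\in Q'$ is good, then $\|S(\gamma_y)\|_{C^0}\le C\delta^2$. Since $S(\gamma)=0$, it follows that $\|DS_\gamma(h^{zz}(y))\|_{C^0}\le C\delta^2$. Hence
\[
\|DS_\gamma(P^{zz}(y))\|_{C^0}\le C\theta^m\delta.
\]
By the Remez inequality \cite{BG}, the coefficients of a polynomial of degree less than $m$ on a unit cube are at most $C(k,m,\omega)$ times its supremum on any subset of measure $\omega$. So every coefficient of $DS_\gamma(P^{zz})$ is at most $C\theta^m\delta$ in $C^0(N)$.

Now apply Lemma \ref{linear} to the coefficients of $P^{zz}$, and put $Z_y=Z(P^{zz}(y))$. By \eqref{semigroup}, the integral term is at most $C\lambda^{-2\Lambda}\theta^m\delta\le C\theta\delta$. Together with \eqref{schauder} and \eqref{taylor}, this yields
\begin{equation}\label{improved}
[H-\Lie_{Z_y}\gamma]'\le C\theta\delta+C_*\delta^2.
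\end{equation}

\emph{Step 4: the new chart.}
Let $\Gamma$ act on each fibre $\{y\}\times N$ by the time one flow of $-Z_y$. The field $Z_y$ is polynomial in $(y-y_*)/\theta K$, with coefficients $O_*(\delta)$ in every $C^q$. Hence, in the norm $[\,\cdot\,]'$,
\[
\Gamma^*(\lambda^{-2}dy^2+\gamma+H)=\lambda^{-2}dy^2+\gamma+(H-\Lie_{Z_y}\gamma)+O_*(\delta^2+\delta/K).
\]
Consider the embedding $\Psi\circ\Phi_{-\lambda^2}^{-1}\circ(\mathrm{id}\times\phi_{-\lambda^2}^{-1})\circ\Gamma$. By \eqref{compare}, it pulls $u(\cdot,-\lambda^2)$ back to $y$, up to an error smaller than any power of $1/K$. Remove this error by an equally small change of the $y$-coordinate. Let $\Psi'$ be the resulting embedding of $3Q'\times N$.

By \eqref{improved}, $[h']\le C\theta\delta+C_*\delta^2\le\delta$. The map $\Psi^{-1}\circ\Psi'$ changes $y$ by at most $1\ll\theta K$, which gives (2).

\emph{Step 5: the distance from a product.}
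Fix $y_0\in4Q'$ and write $h(y_0)=h_1+h_2$. Here $h_1$ is the sum of $h^{zz}(y_0)$ and the $e^{-f}$-weighted mean of $h^{yy}(y_0)$, so that $\|h_2\|_{C^3(N)}\le Cb$. The Ricci--DeTurck flow with the $y$-independent initial perturbation $h_1$ is a product. One factor is flat and static, and the other is $\gamma_{y_0}(t)$, up to diffeomorphisms. Let $H_1$ be its final perturbation.

The difference of two small Ricci--DeTurck flows solves a linear parabolic system with bounded coefficients. The local $C^3$ norm of $\chi h-h(y_0)$ is at most $C(1+|y-y_0|)/K$. So Schauder estimates with a linear weight show that replacing $\chi h$ by $h(y_0)$ changes the solution by $O_*(1/K)$ on $\{|y-y_0|\le2\}$. On that region $\bar g+h(t)$ is therefore within $O_*(\beta)$ of the product flow. With \eqref{compare}, this proves (3) and (4).

Linearizing in $h_2$ gives the more precise statement
\[
H(y_0)=H_1+e^{sL}h_2+O_*(\delta b+1/K)\qquad\text{in }C^3(N).
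\]
A closed shrinker has no parallel unit vector field $\xi$, since $\nabla^2f(\xi,\xi)=\frac12$ is impossible at a maximum of $f$. So, by compactness of $\cN$, the spectrum of $-\Delta_f$ on $1$-forms and on functions of weighted mean zero has a lower bound $c_0>0$. Thus $\|e^{sL}h_2\|_{C^3}\le C\lambda^{2c_0}b$.

Pulling back by $\Gamma$ changes $b$ by a bounded factor and a term $O_*(\delta/K)$. Hence $b'\le(C\lambda^{2c_0}+C_*\delta)b+C_*/K$. This proves (1) with $c=\min(c_0,\frac14)$.
\end{proof}

\subsection{Trees of charts}
Fix $\eta,m,\omega$ and the resulting $\theta,\lambda,\delta$. An \emph{$\varepsilon$-root} is a chart $\Psi_0$, of scale $r_0$ over a cube $Q_0$, on which $[h]$, $\beta$ and $|G(\cdot,-r_0^2)-I|$ are all at most $\varepsilon$.

Put $r_j=\lambda^jr_0$, and call $Q_0$ \emph{live} of level $0$. Suppose that $Q$ is live of level $j$, with a chart $\Psi_Q$ of scale $r_j$. Divide it into $\theta^{-k}$ equal cubes $Q'$ of level $j+1$. If the good points of $Q'$ have measure at least $\omega|Q'|$, then $Q'$ is live and receives the chart of Proposition \ref{step}. Otherwise $Q'$ is \emph{stopped}.

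The number $K$ grows by at least the factor $\lambda^{-1/2}$ at each level. So (1) and (3) of Proposition \ref{step} give, for the charts of level $j$,
\begin{equation}\label{geom}
\beta\le C_*\varepsilon\lambda^{cj},\qquad|G-I|\le C_*\varepsilon.
\end{equation}
Hence \eqref{hyp} persists if $\varepsilon$ is small, which we always assume. We call the resulting family of charts a \emph{tree}.

\begin{lemma}\label{root}
Suppose that $(M,g_{\rho_i},x_i)$ converges, with model $\R^k\times N$ and $N\in\cN$. Then there are heat maps $u_i$ on $[-\rho_i^2,0)$, with $|du_i|\le2$, whose rescalings converge to the coordinate $y$.

For any heat maps whose rescalings so converge, any $\varepsilon,A>0$ and all large $i$, there is an $\varepsilon$-root over $[-A\rho_i,A\rho_i]^k$. Its scale is $c(\varepsilon,A)\rho_i\le\rho_i/2$, and its rescaled image converges to $[-3A,3A]^k\times N$.
\end{lemma}
\begin{proof}
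Cut $y$ off slowly outside larger and larger balls, transplant it to $M$, and solve the heat equation. Solutions with bounded gradient on the limit flow are unique. So the rescalings converge to $y$, and they do so smoothly for $t>-1$. At a time close enough to $0$ to make $K\geq2/\varepsilon$, take the embeddings given by the convergence. Adjust their $y$-coordinate so that it equals $u_i$.
\end{proof}

\begin{lemma}\label{good}
Consider a sequence of charts satisfying \eqref{hyp}, with $r_i\to0$ and $\beta_i\to0$, and points $y_i\in Q_i$. Along a subsequence, the fibre metrics $\gamma_{y_i}$ converge smoothly, up to diffeomorphisms, to a closed manifold $N'$. The model based on these fibres is $\R^k\times N'$, and the rescaled and centred heat maps converge to a linear function of $\R^k$. If $N'\in\cN$, then $y_i$ is good for large $i$.
\end{lemma}
\begin{proof}
In the charts, the metrics subconverge in $C^2$ to a product which is independent of $y$. The fibres are level sets of heat maps, whose rescaled derivatives are all bounded and whose Gram matrices are close to $I$. So the fibres converge smoothly.
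\end{proof}

Given a tree, put $U=\im\Psi_0$, and
\[
M_B=U\cap u_0^{-1}(B),\qquad F_t(y)=U\cap u(\cdot,t)^{-1}(y).
\]
Since $K$ is large, $M_B$ is a union of fibres of $\pi$ when $B\subset Q_0$, and $\Omega=\pi(M_{\inte Q_0})$ is open in $X$. Induction on the level, using \eqref{drift} and Proposition \ref{step}(2), shows that
\begin{equation}\label{nest}
M_{\frac32Q}\subset\im\Psi_Q\qquad\text{for every live cube }Q.
\end{equation}
Let $Y_j$ be the union of the live cubes of level $j$, and put $Y=\bigcap_jY_j$.

\begin{proposition}\label{limit}
For every $y\in Y$ the following hold.
\begin{enumerate}
\item The set $\pi(M_{\{y\}})$ is a single point.
\item There is a matrix $G_0(y)$ with $|G(\cdot,t)-G_0(y)|\le C|t|^{c/2}$ on $F_t(y)\cup M_{\{y\}}$. Here $C$ depends on the tree but not on $y$.
\item As $t\to0$, $(F_t(y),|t|^{-1}g(t))$ converges smoothly, up to diffeomorphisms, to a closed shrinker $N_y$. The only tangent flow at points of $M_{\{y\}}$ is $\R^k\times N_y$.
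\end{enumerate}
\end{proposition}
\begin{proof}
Choose nested live cubes $Q_j\ni y$. By \eqref{drift}, any limit of points $x_j\in F_{-r_j^2}(y)$ belongs to $M_{\{y\}}$, so this set is not empty.

Let $t\in[-r_j^2,-r_{j+1}^2]$. By \eqref{drift} and \eqref{nest}, the set $F_t(y)\cup M_{\{y\}}$ lies in $\im\Psi_{Q_{j+1}}$. In the chart $\Psi_{Q_j}$ it lies over the ball of radius $3D_2r_j$ about $y$. Its $g(-r_j^2)$-diameter is thus $O(r_j)$, which gives (1). Also, $G(\cdot,-r_j^2)$ oscillates by $O(\beta)$ on it. So (2) follows by summing Proposition \ref{step}(3), using \eqref{geom}.

For (3), let $\gamma_j$ be the fibre metric over $y$ at level $j$. By Lemma \ref{good}, the product of $\R^k$ with any subsequential limit of the $\gamma_j$ is a tangent flow. So these limits are closed shrinkers, and they form a compact set.

Let $I_j\geq0$ be the increase of $\mu$ along $|t|^{-1}\gamma_j(t)$, $t\in[-1,-\lambda^2]$, and put $\mu_j=\mu(\gamma_j)$. On metrics of bounded geometry $\mu$ is Lipschitz with respect to the $C^2$ norm. So Proposition \ref{step}(4) gives
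\[
|\mu_{j+1}-\mu_j-I_j|\le\epsilon_j:=C\lambda^{cj}.
\]
Hence $\mu_j$ converges to some $\mu_\infty$, which is the entropy of every limit.

The flows $\gamma_j(t)$ subconverge to self-similar flows. So for large $j$, Theorem \ref{loj} applies along them, with uniform constants and some $\alpha\in(\frac12,1)$. Perelman's monotonicity formula then gives $I_j\geq C^{-1}(|\mu_j-\mu_\infty|-I_j)_+^{2\alpha}$. Therefore $|\mu_j-\mu_\infty|^{2\alpha}\le CI_j$.

Put $E_j=\mu_\infty-\mu_j+2\sum_{i\geq j}\epsilon_i$. Then $E_j\to0$, and
\[
E_j-E_{j+1}\geq I_j+\epsilon_j\geq C^{-1}E_j^{2\alpha}.
\]
It follows that $E_j\le Cj^{-1-\kappa}$, where $1+\kappa=1/(2\alpha-1)>1$. Choose $\vartheta$ with $1/(2+\kappa)<\vartheta<\frac12$. H\"older's inequality on dyadic blocks of indices gives $\sum_j(E_j-E_{j+1})^\vartheta<\infty$.

Up to diffeomorphisms, and in logarithmic time, the velocity of $|t|^{-1}\gamma_j(t)$ is $-2(\ric+\nabla^2f-\gamma/2)$. All its derivatives are bounded. By interpolation, its $C^0$ norm is at most $C$ times the power $2\vartheta$ of its $L^2$ norm. So the Lipschitz distance from $\gamma_j$ to $\gamma_{j+1}$ is at most $C(I_j^\vartheta+\epsilon_j)$, which is summable. Thus all limits of the $\gamma_j$ are isometric to one shrinker $N_y$.

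Finally, the flows $g_{r_j}$ converge to the self-similar flow of $\R^k\times N_y$, and the rescaled heat maps subconverge to static linear maps. Since $r_{j+1}/r_j$ is constant, this accounts for all the intermediate times.
\end{proof}

\section{The regularity of the terminal space}\label{reg}

\begin{proof}[Proof of Theorem \ref{main}]
The continuity points of a lower semicontinuous function on a compact metric space are dense. Fix $p\in\cR$.

\emph{Step 1: the models near $p$.}
Let $\pi(x_i)\to p$ and $r_i\to0$. Along a subsequence, $x_i\to x\in\pi^{-1}(p)$. For fixed $\zeta,\rho>0$,
\[
\limsup V(x_i,\zeta r_i)\le\lim\Theta(x_i)=\Theta(p),\qquad\liminf V(x_i,r_i/\zeta)\geq V(x,\rho).
\]
Letting $\rho\to0$, we see that $(x_i,r_i)$ is pinched. By \eqref{close}, the same holds for any points at distance $O(r_i)$ from $x_i$ at time $-r_i^2$. So Lemma \ref{spine} shows that every model of such a sequence is $\R^j\times N$, where $N$ is a closed shrinker of diameter at most $D_1$.

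Let $\R^k\times N$ be a tangent flow at some $x\in\pi^{-1}(p)$. If $k=n$, then $x\notin\Sigma$ by \cite{EMT}. The flow then extends smoothly near $x$, and all claims are clear. If $k=0$, then $X$ is a point, and the claims amount to the uniqueness of closed tangent flows \cite{SW,CMZ}. Otherwise $1\le k\le n-2$, and we take $\cN=\cN_k(D_1)$.

\emph{Step 2: no cube is stopped.}
Fix any admissible $\eta$ and $m$, and take $\omega=\frac12$. Suppose that $\varepsilon$ and $r_0$ are small, and that $\pi(U)$ lies in a small neighbourhood of $p$. We claim that all fibres over live cubes are then good. If not, Lemma \ref{good} would give a model $\R^k\times N'$ with $N'$ closed and $N'\notin\cN$, along a sequence as in Step 1. This contradicts Step 1.

Such a root exists by Lemma \ref{root} and \eqref{close}, and its tree has $Y=Q_0$. By Proposition \ref{limit}(1), $u_0$ is a homeomorphism from the neighbourhood $\Omega$ of $p$ onto $\inte Q_0$. By Proposition \ref{limit}(3), the values of $\Theta$ on $\Omega$ are Gaussian densities of members of $\cN_k(2D_1)$. There are only finitely many of these, so $\Theta$ is constant near $p$. Thus $\cR$ is open.

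\emph{Step 3: $G_0$ is smooth.}
Given $q$, choose $\eta<c/2q$ and $m\geq2q$ in Step 2. This is possible because $c$ depends only on $\cN$. The cubes of level $j$ have side $\ell_j=Cr_j^\eta$.

For such a cube $Q$, fix $z\in N$ and consider the function $y\mapsto G(\Psi_Q(y,z),-r_j^2)$. Its derivatives of order $i\le m$ are at most $C\ell_j^{-i}$. By Proposition \ref{limit}(2), it differs from $G_0$ by at most $Cr_j^c$ on $3Q\cap Q_0$. A partition of unity at the scale $\ell_j$ gives functions $G_j$ on $Q_0$, $j\geq1$, with
\[
\|G_j\|_{C^m}\le Cr_j^{-\eta m},\qquad\|G_j-G_0\|_{C^0}\le Cr_j^c.
\]
By interpolation, $\|G_{j+1}-G_j\|_{C^q}\le Cr_j^{c/2-\eta q}$, which is summable. So $G_0\in C^q$.

Now fix one tree as in Step 2, with $|du|\le2$. Take $p'\in\Omega\cap\cR$ and put $y'=u_0(p')$. Consider the heat map $G_0(y')^{-1/2}(u-y')$. At points over $p'$, its rescalings converge to Euclidean coordinates on $\R^k\times N_{y'}$. So Lemma \ref{root} lets us repeat the argument at $p'$ with this heat map, for any $q$. Hence $G_0$ is $C^\infty$ on $u_0(\Omega\cap\cR)$.

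\emph{Step 4: the metric and the fibration.}
Shrink $\Omega$ so that it lies in $\cR$ and $u_0$ identifies it with a ball $B$. Define
\[
g_X=(G_0^{-1})_{ab}\,dy^ady^b,\qquad U_t=U\cap u(\cdot,t)^{-1}(B),\qquad\pi_t=u(\cdot,t).
\]
By \eqref{drift}, $U_t$ stays away from $\partial U$, and (1) holds. By Proposition \ref{limit}, $\pi_t$ is a proper submersion, and (2) and (3) hold.

The fibres of $\pi_t$ have diameter $O(\sqrt{|t|})$. Lifting curves horizontally shows that $d_0$ is at most the distance of $g_X$. For points near $p$, projecting curves gives the reverse inequality, since any curve from such a point which leaves $U_t$ has a definite length.

So $d_0$ is locally the distance of $g_X$. By the Myers--Steenrod theorem, the transition maps between the coordinates $u_0$ are smooth isometries. This completes the proof.
\end{proof}

\section{The decay of the volume}\label{decay}

In this section $k$ is the largest integer such that some model splits $\R^k$. We will see that it agrees with the integer in Theorem \ref{volume}. Clearly $\cR_j=\emptyset$ for $j>k$.

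\begin{lemma}\label{diam}
There is $D_3$ such that every shrinker $N$, for which $\R^k\times N$ is a model, has diameter at most $D_3$.
\end{lemma}
\begin{proof}
We argue as in \cite{Naber}. With the normalization $R+|\nabla f|^2=f$, the potential grows quadratically in the distance from its minimum, with dimensional constants \cite{HM}. If the lemma failed, there would be points $z_i\in N_i$ with $|\nabla f_i|(z_i)\to\infty$. Since $\nabla^2f_i$ is bounded, the functions $(f_i-f_i(z_i))/|\nabla f_i|(z_i)$ would subconverge to a function with parallel unit gradient. This would give a model splitting $\R^{k+1}$.
\end{proof}

If $k=0$, then $X$ is a point, and Theorem \ref{volume} follows from Theorem \ref{main}.

If $k\geq n-1$, then some model is flat, and so it is $\R^n$ by non-collapsing. Pseudolocality \cite{Per} gives $M\setminus\Sigma\neq\emptyset$. Since $R\geq-C$, the measure $e^{-Ct}dV_{g(t)}$ decreases in $t$. Its limit is $dV_{g(0)}$ on $M\setminus\Sigma$, and is zero on $\Sigma$ by \cite{EMT}. Again Theorem \ref{volume} follows.

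From now on, $1\le k\le n-2$, $\cN=\cN_k(D_3)$, $\eta=\frac12$, and $m$ is fixed.

\subsection{The covering}
Given $\zeta>0$, a \emph{piece} $(E,r,v)$ is a non-empty set $E$ of size $r\le\zeta$ on which $V(\cdot,r/\zeta)\geq v$.

\begin{lemma}\label{cover}
There are $\zeta,c_1>0$ and $C_1<\infty$ with the following property. Let $(E,r,v)$ be a piece and $0\le\rho<r$. Then $E$ is the union of a set $E_*$ and of pieces $(E_a,r_a,v)$ and $(E_b,r_b,v+\zeta)$, such that
\[
\sum_ar_a^k\le\tfrac12r^k,\qquad\sum_br_b^k\le C_1r^k,\qquad c_1\rho\le r_a,r_b\le\tfrac12r.
\]
If $\rho>0$, then $E_*$ is a union of $C_1(r/\rho)^k$ sets of size $\rho$. If $\rho=0$, then $E_*$ is empty or lies in $M_{Y\cap\inte Q_0}$ for some tree.
\end{lemma}
\begin{proof}
Let $E'\subset E$ have size $r'\le r$. If $x\in E'$ and $(x,r')$ is not $\zeta$-pinched, then $V(x,\zeta r')>v+\zeta$. These points therefore form at most $C(\zeta)$ pieces $(E_b,\zeta^2r',v+\zeta)$. So only the pinched points need to be covered efficiently.

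\emph{A dichotomy.} There is $\sigma\in(0,\frac12)$ such that, given $\varepsilon$, one of the following holds once $\zeta$ is small.
\begin{enumerate}
\item[(i)] The points $x\in E$ for which $(x,r)$ is $\zeta$-pinched form a union of at most $\frac12\sigma^{-k}$ sets of size $\sigma r$.
\item[(ii)] $E\subset M_{\inte Q_0}$ for an $\varepsilon$-root of scale $r_0=c(\varepsilon)r$, where $Q_0$ has side $(2D_2+12)r$.
\end{enumerate}
To see this, take a sequence of counterexamples with $\zeta_i\to0$. Blow up at pinched points, and write the model as $\R^j\times N$ as in Lemma \ref{spine}. If $j=k$, then Lemmas \ref{diam} and \ref{root} and \eqref{drift} give (ii). If $j<k$, then by Lemma \ref{spine} the limits of the pinched points are covered by $C\sigma^{1-k}$ balls of radius $\sigma/3$ at time $-\sigma^2$. Here $C$ is independent of $\sigma$, so (i) holds if $C\sigma\le\frac12$.

In case (i) we are done, with $E_*=\emptyset$. In case (ii), if $r_0<\rho$, take $E_*=E$. Otherwise let $J$ be the last level with $r_J\geq\rho$, and put $E_*=E\cap M_{Y_J}$. When $\rho=0$ this means $J=\infty$ and $Y_J=Y$. By \eqref{nest} and \eqref{drift}, the set $E_*$ has the required form.

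\emph{The stopped cubes.} Let $Q'$ be a stopped cube of level $j+1\le J$, with parent $Q$. Divide $Q'$ into equal cubes $P$ of side between $r_j$ and $2r_j$. By \eqref{nest} and \eqref{drift}, the set $M_P\cup\Psi_Q(P\times N)$ has $g(-r_j^2)$-diameter at most $D_4r_j$. So $M_P$ is a union of at most $D_5$ sets of size $r_j$. The constants $D_4$ and $D_5$ depend only on the flow. We fix $\omega$ so that
\[
D_5\,\omega\,(2D_2+12)^k\le\tfrac12,
\]
and this determines $\theta$ and $\delta$.

Suppose that $M_P$ contains a point $x$ for which $(x,r_j)$ is $\zeta$-pinched. If $\varepsilon$ and $\zeta$ are small, then every $y\in P$ is good. Indeed, along a sequence of counterexamples, the limit $N'$ of Lemma \ref{good} would be a shrinker by Lemma \ref{spine}. It would then lie in $\cN$ by Lemma \ref{diam}.

Since $Q'$ is stopped, these cubes $P$ have total volume less than $\omega|Q'|$. They give the pieces $(E_a,r_j,v)$. The stopped cubes have disjoint interiors, so
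\[
\sum_ar_a^k\le D_5\,\omega\,|Q_0|\le\tfrac12r^k.
\]
By the first paragraph, the other cubes $P$ give pieces $E_b$ with $\sum_br_b^k\le C|Q_0|$.
\end{proof}

Apply Lemma \ref{cover} repeatedly to all pieces of size greater than $\rho$, starting from a piece $(E,r,0)$. Since $V\le1$, the number $v$ increases at most $1/\zeta$ times along any chain of pieces. Each of the other steps halves the sum of the $k$-th powers of the sizes. So this sum, taken over all generations, is at most $Cr^k$.

Put $\mm_t=|t|^{-(n-k)/2}dV_{g(t)}$. Taking $\rho=\sqrt{|t|}$, we cover $E$ by $C(r/\rho)^k$ sets whose sizes are comparable to $\rho$. Hence
\begin{equation}\label{upper}
\mm_t(E)\le Cr^k\qquad\text{if $E$ has size $r$ and }\sqrt{|t|}\le r\le\zeta.
\end{equation}
In particular, the masses $\mm_t(M)$ are bounded. Let $\mm$ be any subsequential weak limit of $\pi_*\mm_t$.

If $E$ has size $r$, then $\pi(E)$ has an open neighbourhood whose preimage has $g(-r^2)$-diameter at most $Cr$. So $\mm(\pi(E))\le Cr^k$ in the sense of outer measure.

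Now write $M$ as a finite union of pieces, and take $\rho=0$. For each $i$, the points that never enter a set $E_*$ are covered by the pieces of generation $i$. The sum of the $k$-th powers of their sizes tends to zero. We conclude that
\begin{equation}\label{carried}
\mm\text{ is carried by countably many sets }\pi(M_{Y\cap\inte Q_0}).
\end{equation}
These sets do not depend on the subsequence.

\subsection{The limit measure}

\begin{lemma}\label{formula}
For every tree, the measure $\nu=(u_0)_*(\mm|_\Omega)$ equals $w\,dy$ on $Y\cap\inte Q_0$, where $w(y)=\vol(N_y)(\det G_0(y))^{-1/2}$.
\end{lemma}
\begin{proof}
By \eqref{drift}, the measures $\nu_t=u(\cdot,t)_*(\mm_t|_U)$ converge to $\nu$ on $\inte Q_0$ along our subsequence. Let $t\in[-r_j^2,-r_{j+1}^2]$. By the coarea formula, $\nu_t$ has the density
\[
w_t(y)=|t|^{-\frac{n-k}2}\int_{F_t(y)}(\det G)^{-1/2}
\]
on $Y_{j+1}$. There, $F_t(y)$ lies in a set of diameter $O(\sqrt{|t|})$, $G$ is close to $I$, and $|\nabla^2u|\le C|t|^{-1/2}$. So $w_t\le C$. By Proposition \ref{limit}, $w_t\to w$ on $Y$.

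Let $Q'$ be a stopped cube of level $i+1\le j+1$. Its preimage in $U$ under $u(\cdot,t)$ is a union of $C|Q'|r_i^{-k}$ sets of size $r_i$. So $\nu_t(Q')\le C|Q'|$ by \eqref{upper}. For each fixed $i$ it follows that
\[
|\nu_t-w1_Y\,dy|(\inte Y_i)\le C|Y_i\setminus Y|+o(1)\qquad\text{as }t\to0.
\]
Let $t\to0$ and then $i\to\infty$. This proves the lemma away from the faces of the cubes. For a face $F$, the set $M_{Y\cap F}$ is a union of $Cr_j^{1-k}$ sets of size $r_j$, for every $j$. So $\nu(Y\cap F)=0$.
\end{proof}

\begin{lemma}\label{lower}
Let $u$ be a heat map defined at time $-r^2$, and let $B\subset\R^k$ be a closed ball of radius $(2D_2+2)r$. Let $\iota:B\to M$ be continuous, with $|u(\iota(y),-r^2)-y|\le r$. Then $\mm(\pi(\iota(B)))>0$.
\end{lemma}
\begin{proof}
Let $t>-r^2$. By \eqref{drift} and Brouwer's theorem, the image of $u(\iota(\cdot),t)$ contains the concentric ball of radius $r$. Choose $C^{-1}(r/\sqrt{|t|})^k$ points of this ball at mutual distance at least $10\sqrt{|t|}$, and a preimage of each in $\iota(B)$. Since $|du|\le4$, the $g(t)$-balls of radius $\sqrt{|t|}$ about these preimages are disjoint. By non-collapsing, their union has $\mm_t$-measure at least $C^{-1}r^k$. Let $t\to0$ and use \eqref{close}.
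\end{proof}

\begin{proof}[Proof of Theorem \ref{volume}]
The map $u_0$ is injective on $\pi(M_Y)$. So \eqref{carried} and Lemma \ref{formula} determine $\mm$, and therefore $\pi_*\mm_t\to\mm$. Uniqueness of tangent flows over $\mm$-almost every point follows from \eqref{carried} and Proposition \ref{limit}.

Take a model which splits $\R^k$. Cut off its Euclidean coordinate slowly in the distance from the base point, and transplant it to $M$. This gives the data of Lemma \ref{lower}, so $\mm\neq0$.

Apply Lemma \ref{formula} to the trees of Section \ref{reg}. It gives $d\mm=\vol(N_p)\,dV_{g_X}$ on $\cR_k$. In particular, $\cR_k$ lies in the support $F$ of $\mm$.

It remains to show that $\cR_k$ is dense in $F$. This also shows that $\cR_k\neq\emptyset$, and so identifies $k$. The continuity points of $\Theta|_F$ are dense in $F$; let $p$ be one of them. Argue as in Step 1 of Section \ref{reg}. Given $\zeta'>0$, for every small enough neighbourhood $W$ of $p$ and all small $r$, the pair $(x,r)$ is $\zeta'$-pinched whenever $\pi(x)\in F\cap W$.

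Since $\mm(W)>0$, some point over $W$ has tangent flow $\R^k\times N$ with $N\in\cN$. Lemma \ref{root} then gives roots of arbitrarily small scale with $\pi(U)\subset W$. Apply Lemma \ref{lower} to the discs $\Psi_Q(B\times\{z\})$ in the resulting tree. It shows that each fibre over a live cube of level $j$ lies within distance $Cr_j$ of a point of $\pi^{-1}(F\cap W)$.

As in the proof of Lemma \ref{cover}, all these fibres are good if $\varepsilon$ and $\zeta'$ are small. Hence $Y=Q_0$, and every tangent flow over the open set $\Omega\subset W$ is of the form $\R^k\times N_y$. Since $\cR$ is dense, $\Omega$ meets $\cR_k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Since the volume tends to zero, $k\le n-2$. Hence $\Sigma=M$. No model splits $\R^{k+1}$, so $\Sigma=\Sigma_k$, and (1) follows from Theorem \ref{volume}.

In (2) the case $k=0$ is trivial, so assume $k\geq1$ and $n-k\in\{2,3\}$. We claim that the limit $N'$ in Lemma \ref{good} always belongs to $\cN$. It is diffeomorphic to a closed shrinker, hence to a spherical space form. By \cite{Kot2}, the universal cover of the blow-up limit splits for all $t<0$. Its closed factor is a non-collapsed ancient flow of Type I. This flow has positive curvature operator, by \cite{Chen} and the strong maximum principle. So it is round, by \cite{Ni}. It becomes extinct exactly at $t=0$, since otherwise $\R^n$ would be a model. Thus $N'$ is a shrinker, and the claim follows.

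Consequently, if $\varepsilon$ and $\zeta$ are small, no cube is stopped in the trees of \eqref{carried}. In each such tree the limits $N_y$ are round and mutually diffeomorphic, so $\Theta$ is constant on $\Omega$. Hence $\Omega\subset\cR_k$, and \eqref{carried} gives (2).
\end{proof}

\end{document}
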